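\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{maincor}[mainthm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{fact}[thm]{Fact}
\theoremstyle{remark}
\newtheorem{eg}[thm]{Example}
\numberwithin{equation}{section}
\setlist[enumerate,1]{label=\textnormal{(\arabic*)},leftmargin=2.3em}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Mon}{Mon}
\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\ev}{ev}
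\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Lb}{\bar{\Lambda}}
\newcommand{\Db}{\mathrm{D}^{\mathrm{b}}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calW}{\mathcal{W}}
\newcommand{\cox}{\mathsf{c}}
\newcommand{\Serre}{\mathsf{S}}

\title[Subgroups of bounded abelian $p$-groups]{Classification of subgroups of bounded abelian $p$-groups via reflection functors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In this paper, we classify the subgroups of finite abelian groups of exponent $p^6$, which is the remaining non-wild case of a problem of Birkhoff. More generally, for $n\leq 11$, we construct a bijection between the isomorphism classes of submodule embeddings over $\Z/p^n$ and over $\F_p[z]/(z^n)$. It preserves direct sums, types, and the orders of all homomorphism and automorphism groups. The same holds for monic representations of any Dynkin quiver whose Coxeter number $h$ satisfies $(h-2)(n-4)<8$. The proof uses reflection functors, defined by mapping cones, to produce a family of t-structures that is shifted by the Serre functor. These t-structures select filtrations that serve as a substitute for the missing grading of $\Z/p^n$.
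\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Finite abelian $p$-groups are classified by partitions, and so are nilpotent operators on finite-dimensional vector spaces. By a theorem of Hall, the analogy extends to counting: the number of subgroups of given type and cotype equals the number of invariant subspaces of that type and cotype over $\F_p$; see \cite[Chapter~II]{Mac}. Birkhoff \cite{Bir} posed the finer problem of classifying the subgroups $A\subset B$ up to automorphisms of $B$. Its difficulty is governed by the least $n$ such that $p^nB=0$.

For $n\leq5$, there are finitely many indecomposable pairs $A\subset B$, and the list was completed by Richman and Walker \cite{RW}. For $n\geq7$, Ringel and Schmidmeier \cite{RS06} proved that the problem is wild. For $n=6$, they solved the analogous problem for invariant subspaces over an arbitrary field $k$ in \cite{RS08}, and Kussin, Lenzing, and Meltzer \cite{KLM} explained the answer by a weighted projective line. Both works rest on the grading of $k[z]/(z^6)$. The ring $\Z/p^6$ has no such grading, and to our knowledge Birkhoff's problem has remained open for $n=6$.

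This case belongs to a general comparison problem: does the classification over $\Z/p^n$ agree with the one over $\F_p[z]/(z^n)$? Gao, K\"ulshammer, Kvamme, and Psaroudakis \cite{GKKP} proved that it does for monic representations of every finite acyclic quiver when $n\leq3$; see also the survey \cite{Kva}. They use an additive equivalence between the stable module categories of the two rings. No such equivalence exists for $n\geq4$, since $p$ then acts non-trivially on one of these categories.

To state our results, we fix some terminology. Let $R$ be a discrete valuation ring with uniformizer $\pi$ and residue field $k$. A representation $M$ of a quiver $Q$ is \textit{monic} if the map $\bigoplus_{u\to v}M_u\to M_v$ is injective for every vertex $v$. Let $\Mon(Q,R/\pi^n)$ denote the category of monic representations in finitely generated $R/\pi^n$-modules, and let $\langle M,N\rangle$ denote the length of the $R$-module $\Hom(M,N)$. For $Q=(1\to2\to\dots\to m)$, the objects are chains $M_1\subset\dots\subset M_m$, and the Coxeter number is $m+1$. Birkhoff's problem is the case $m=2$ and $R=\Z_{(p)}$.

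\begin{mainthm}[Theorem~\ref{thm:comparison}]\label{main:A}
Let $Q$ be a Dynkin quiver with Coxeter number $h$, and let $n\geq2$ satisfy $(h-2)(n-4)<8$. Then there exists a bijection $\Phi$ from the isomorphism classes in $\Mon(Q,R/\pi^n)$ to those in $\Mon(Q,k[z]/(z^n))$ such that
\begin{enumerate}
\item $\Phi(M\oplus N)\simeq\Phi M\oplus\Phi N$, so that indecomposables correspond to indecomposables;
\item $\langle\Phi M,\Phi N\rangle=\langle M,N\rangle$;
\item $M_v$ and $(\Phi M)_v$ have the same type for every vertex $v$;
\item $|\Aut M|=|\Aut\Phi M|$ if $k$ is finite.
\end{enumerate}
\end{mainthm}

The inequality holds for every Dynkin quiver if $n\leq4$. For $Q=A_2$, it holds precisely when $n\leq11$. We therefore obtain the following refinement of Hall's theorem, which includes five wild cases.

\begin{maincor}[Corollary~\ref{cor:orbits}]\label{main:B}
Let $B$ be a finite abelian group with $p^{11}B=0$, and let $V$ be the nilpotent $\F_p[z]$-module of the same type. There exists a bijection between the $\Aut(B)$-orbits of subgroups of $B$ and the $\Aut(V)$-orbits of submodules of $V$ that preserves type, cotype, and the size of the orbit.
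\end{maincor}

In a smaller range, the bijection is canonical and has a direct description. A \textit{lift} of a graded representation $X$ over $k[z]/(z^n)$ is a filtered representation over $R/\pi^n$ with associated graded representation $X$, where $z$ is induced by $\pi$; see Definition~\ref{def:lift}.

\begin{mainthm}[Theorem~\ref{thm:tame}]\label{main:C}
Suppose that $(h-2)(n-2)\leq4$. Then every indecomposable graded monic representation of $Q$ over $k[z]/(z^n)$ has a lift, unique up to isomorphism. Forgetting the filtration gives a bijection from these graded representations, taken up to isomorphism and degree shift, to the isomorphism classes of indecomposables in $\Mon(Q,R/\pi^n)$.
\end{mainthm}

The case $Q=A_2$ and $n=6$ settles Birkhoff's problem for the exponent $p^6$.

\begin{maincor}[Corollary~\ref{cor:Birkhoff}]\label{main:D}
For every prime $p$, lifting the list of Ringel and Schmidmeier over $\F_p$ gives a complete list, without repetitions, of the indecomposable pairs $A\subset B$ of finite abelian groups with $p^6B=0$.
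\end{maincor}

Our use of reflection functors has a parallel in Hashimoto's work \cite{Has} on C*-algebras over finite spaces. There, the reflection functors of Bern\v{s}te\u{\i}n, Gel'fand, and Ponomarev \cite{BGP} are defined with mapping cones in place of kernels and cokernels, and two of their properties are exploited. They are equivalences, so the orientation can be chosen freely. In type A, they also permute the functors that evaluate an object on its subquotients, up to suspension. In derived categories, reflections by mapping cones go back to Happel \cite{Hap} and Ladkani \cite{Lad}, and this algebraic form is the one we need.

We use both properties in Section~\ref{sec:reflection}, in the singularity category of graded representations. We close the family of representations induced from the vertices under the Coxeter functor, and attach an integer, the \textit{level}, to each resulting object. After reflecting to the alternating orientation, one sees that each bound on the level defines a t-structure. The Serre functor shifts these t-structures by a known amount, which forces extension groups to vanish in most degrees; see Corollary~\ref{cor:vanishing}.

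In Section~\ref{sec:filtered}, we show that every monic representation over $R/\pi^n$, up to projective summands, has a filtration whose associated graded representation has levels between $0$ and $2h-1$. In Section~\ref{sec:comparison}, we show that it is determined by this graded representation and one extension class, and that the class can be normalized independently of $R$. Section~\ref{sec:application} contains the applications to abelian groups.

Several ingredients have precedents. The description of the graded singularity category by a tensor product of path algebras is known; see \cite{KLM,Lu}. Our t-structures are a coarse analogue, without a central charge, of the stability conditions of Kajiura, Saito, and Takahashi \cite{KST} and Toda \cite{Tod}. The step that improves a filtration is Langton's elementary modification \cite{Lan}. The obstruction calculus is standard, and we recognize modules from lengths of homomorphism modules as Auslander and Bongartz did \cite{Bon}.

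For $7\leq n\leq11$, our result identifies two wild problems and does not produce a list of pairs. We do not know whether Corollary~\ref{main:B} remains true for $n\geq12$.

\section{Monic representations}\label{sec:monic}

In this section, we collect the facts about monic representations that we need. The following data are fixed for the rest of the paper:
\begin{itemize}
\item a discrete valuation ring $R$ with uniformizer $\pi$ and residue field $k$;
\item an integer $n\geq2$;
\item a Dynkin quiver $Q$ of type A, D, or E with Coxeter number $h$.
\end{itemize}
We put
\[
\Lambda:=R/\pi^n,\qquad \Lb:=k[z]/(z^n),\qquad \kappa:=hn-2h-2n.
\]
The hypotheses of Theorems~\ref{main:A} and~\ref{main:C} read $\kappa<2h$ and $\kappa\leq0$, respectively. Every statement about $\Lambda$ applies to $\Lb$, by taking $R=k[[z]]$.

\subsection{Induced representations and lengths}

All modules are finitely generated, and representations of $Q$ over $\Lambda$ are identified with $\Lambda Q$-modules. The \textit{type} of a $\Lambda$-module $C\simeq\bigoplus_iR/\pi^{\lambda_i}$ is the partition $\lambda$. It is determined by the lengths of $\Hom(R/\pi^i,C)$ for $1\leq i\leq n$, and also by those of $\Hom(C,R/\pi^i)$.

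For a vertex $v$ and a $\Lambda$-module $C$, let $I_v(C)$ be the representation with value $C$ at the vertices that can be reached from $v$ by a directed path, with identity maps between them, and with value $0$ elsewhere. The functor $I_v$ is exact and left adjoint to $M\mapsto M_v$. The indecomposable projective representations are the $I_v(\Lambda)$.

The next two lemmas are essentially known; see \cite{LZ} and \cite{Bon}. Proofs are given in Appendix~\ref{app:proofs}.

\begin{lem}\label{lem:monic}
\leavevmode
\begin{enumerate}
\item Projective representations are monic. Subrepresentations and extensions of monic representations are monic.
\item If $M$ is monic and $P$ is projective, then $\Ext^i(M,P)=0$ for $i\geq1$.
\item Every monic representation embeds into a projective one.
\end{enumerate}
\end{lem}

\begin{lem}\label{lem:lengths}
Let $M$ and $M'$ be monic.
\begin{enumerate}
\item If $\langle M,N\rangle=\langle M',N\rangle$ for all monic $N$, then $M\simeq M'$.
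\item The multiplicity of $I_v(\Lambda)$ as a direct summand of $M$ is
\[
\langle M,I_v(\Lambda)\rangle-\langle M,\rad I_v(\Lambda)\rangle.
\]
\item If $M$ is indecomposable, then the length of $\End M/\rad\End M$ is the greatest common divisor of the numbers $\langle M,N\rangle$ for $N$ monic.
\end{enumerate}
\end{lem}

\subsection{Graded representations}

We grade $\Lb Q$ by placing $z$ in degree $1$ and $kQ$ in degree $0$. A \textit{graded representation} is a graded $\Lb Q$-module. Its shifts are given by $X(j)_i:=X_{i+j}$. Morphisms have degree $0$. We write $\Ext^i(X,Y)_j$ for the $i$-th extension group of $X$ by $Y(j)$ in the category of graded representations, and $\Hom(X,Y)_j$ when $i=0$.

Let $\calD$ be the quotient of the bounded derived category of graded representations by the perfect complexes. Let $\calS$ be the corresponding quotient for graded $\Lb$-modules. We write $\calD(X,Y)$ and $\calS(J,J')$ for their morphism spaces.

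By Lemma~\ref{lem:monic}, applied to $Q$ and its opposite, the algebra $\Lb Q$ has injective dimension at most $1$ on both sides, and its Gorenstein projective modules are the monic representations. Buchweitz's theorem \cite{Buc}, in its graded form, therefore gives the following.

\begin{fact}\label{fact:Buchweitz}
The category $\calD$ is equivalent to the stable category of the Frobenius category of graded monic representations. Thus every object of $\calD$ is isomorphic to a graded monic representation. For graded monic $X$ and $Y$, the space $\calD(X,Y)$ consists of the morphisms $X\to Y$ modulo those factoring through a projective, and $\calD(X,Y(j)[i])=\Ext^i(X,Y)_j$ for $i\geq1$.
\end{fact}

\section{Reflection functors and levels}\label{sec:reflection}

In this section, we construct a family of t-structures on $\calD$. No inequality between $h$ and $n$ is assumed.

\subsection{Reflection functors and heights}

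Let $X$ be a bounded complex of representations of $Q$, either in vector spaces or in graded $\Lb$-modules. The \textit{reflection} of $X$ at a sink $v$, respectively at a source $v$, is obtained by replacing $X_v$ with
\[
\Cone\Bigl(\bigoplus_{u\to v}X_u\to X_v\Bigr)[-1],
\quad\text{respectively}\quad
\Cone\Bigl(X_v\to\bigoplus_{v\to u}X_u\Bigr),
\]
and reversing the arrows at $v$. Reflecting once at each vertex, always at a sink, defines the \textit{Coxeter functor} $\cox$.

Let $P_v$ denote the indecomposable projective $kQ$-module at $v$. We recall the following classical results; see \cite{BGP,Gab} and \cite[Chapter~I]{Hap}.

\begin{fact}\label{fact:Dynkin}
The reflections are equivalences between the bounded derived categories of the orientations of $Q$ over $k$, and $\cox[1]$ is a Serre functor of $\Db(kQ)$. The objects $\cox^mP_v$, for $m\in\Z$ and vertices $v$, list the indecomposables of $\Db(kQ)$ without repetition. Choose integers $\hgt P_v$ with $\hgt P_u=\hgt P_v+1$ for each arrow $u\to v$, and define the \textit{height} by $\hgt\cox^mP_v:=\hgt P_v-2m$. For indecomposables $U$ and $U'$, the following hold.
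\begin{enumerate}
\item $\hgt U[1]=\hgt U+h$.
\item If $\Hom(U,U')\neq0$, then $\hgt U\leq\hgt U'$.
\item For each $q\in\Z$, the sum $T^Q_q$ of the indecomposables of heights $q$ and $q+1$ is a tilting object. Its endomorphism algebra is the path algebra of an alternating orientation of $Q$, that is, one in which every vertex is a sink or a source.
\end{enumerate}
\end{fact}

In (3), a sequence of reflections carries $T^Q_q$ to the sum of the indecomposable projectives for the alternating orientation. If $\Hom(T^Q_q,U)\neq0$, then also $\Hom(U,\cox T^Q_q[1])\neq0$ by Serre duality. Hence
\begin{equation}\label{eq:heart}
\Hom(T^Q_q,U)\neq0\quad\Longrightarrow\quad q\leq\hgt U\leq q+h-1.
\end{equation}

The indecomposables of $\calS$ are the modules $J_{a,b}:=z^ak[z]/z^bk[z]$ for integers $a,b$ with $0<b-a<n$. Graded $\Lb$-modules are modules over the repetitive algebra of a linearly oriented quiver $A_{n-1}$, so $\calS\simeq\Db(kA_{n-1})$ by \cite[Chapter~II]{Hap}. Thus Fact~\ref{fact:Dynkin} and \eqref{eq:heart} apply to $\calS$, with $n$ in place of $h$. Here the Coxeter functor sends $J$ to $J(-1)$, and we take $\hgt J_{a,b}:=-(a+b)$. In particular,
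\[
\hgt J(1)=\hgt J+2,\qquad \hgt J[1]=\hgt J+n.
\]
We denote the tilting objects in $\calS$ by $T^{\calS}_q$.

\subsection{Elementary objects}

The tensor product over $k$ induces a functor $\Db(kQ)\times\calS\to\calD$ that is triangulated in each variable. It commutes with mapping cones, so $\cox(U\otimes J)\simeq\cox U\otimes J$.

\begin{defn}
An object of $\calD$ is \textit{elementary} if it is isomorphic to $U\otimes J$ for indecomposables $U\in\Db(kQ)$ and $J\in\calS$. Its \textit{level} is
\[
\ell(U\otimes J):=n\hgt U+h\hgt J.
\]
\end{defn}

Thus the elementary objects form the orbits of the induced representations $P_v\otimes J$ under the Coxeter functor. Part (2) of the next lemma shows that the level depends only on the isomorphism class. We write $(-)^*$ for the $k$-dual.

\begin{lem}\label{lem:Kunneth}
Let $U,U'\in\Db(kQ)$ and $J,J'\in\calS$.
\begin{enumerate}
\item $\calD(U\otimes J,U'\otimes J')\simeq\bigoplus_{i\in\Z}\Hom(U,U'[i])\otimes\calS(J,J'[-i])$.
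\item If $E$ and $E'$ are elementary and $\calD(E,E')\neq0$, then $\ell(E)\leq\ell(E')$.
\item $\calD(U\otimes J,X)^*\simeq\calD(X,\cox U[1]\otimes J(-1)[1])$, naturally in $X\in\calD$.
\end{enumerate}
\end{lem}

\begin{proof}
Represent $U$ by a bounded complex of projectives, and put $\ev_U:=\Hom_{kQ}(U,-)$. This functor takes complexes of graded representations to complexes of graded $\Lb$-modules. Its left adjoint is $U\otimes-$. Its right adjoint is $\Hom_{kQ}(U,kQ)^*\otimes-$, and $\Hom_{kQ}(U,kQ)^*\simeq\cox U[1]$ in $\Db(kQ)$. All three functors preserve quasi-isomorphisms. They also preserve perfect complexes, because $kQ$ has finite global dimension. Hence the adjunctions descend to $\calD$ and $\calS$.

The first adjunction and the isomorphism
\[
\ev_U(U'\otimes J')\simeq\bigoplus_i\Hom(U,U'[i])\otimes J'[-i]
\]
give (1). If the four objects are indecomposable and the $i$-th summand in (1) is non-zero, then $\hgt U\leq\hgt U'+ih$ and $\hgt J\leq\hgt J'-in$. Multiplying by $n$ and $h$, respectively, and adding gives (2). Finally,
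\[
\calD(U\otimes J,X)^*\simeq\calS(J,\ev_UX)^*\simeq\calS(\ev_UX,J(-1)[1]),
\]
and the second adjunction gives (3).
\end{proof}

We now pass to the alternating orientation in both tensor factors. The purpose is to obtain a heart in which the levels of elementary objects vary by less than $2hn$.

\begin{lem}\label{lem:tilting}
Let $q\in\Z$ and $T:=T^Q_0\otimes T^{\calS}_q$. The algebra $\End T$ has finite global dimension, and there is an equivalence $\calD\simeq\Db(\End T)$ taking $T$ to the free module of rank one. Let $\calH\subset\calD$ correspond to the module category. Then every elementary object has the form $E[i]$, where $i\in\Z$ and $E\in\calH$ is elementary with
\begin{equation}\label{eq:spread}
hq\leq\ell(E)\leq hq+2hn-h-n.
\end{equation}
Moreover, $T$ is a direct sum of such objects $E$.
\end{lem}

\begin{proof}
By Lemma~\ref{lem:Kunneth}(1), we have $\calD(T,T[i])=0$ for $i\neq0$, and $\End T$ is a tensor product of two path algebras of acyclic quivers. The thick subcategory generated by $T$ contains every $U\otimes J$. It therefore contains all simple graded representations and equals $\calD$. By Fact~\ref{fact:Buchweitz}, the category $\calD$ is algebraic and idempotent complete, so Keller's tilting theorem \cite{Kel} gives the equivalence.

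An elementary object is a translate of some $E=U\otimes J$ with $0\leq\hgt U\leq h-1$ and $q\leq\hgt J\leq q+n-1$. These bounds imply \eqref{eq:spread}, and they hold for the summands of $T$. By \eqref{eq:heart} and Lemma~\ref{lem:Kunneth}(1), we have $\calD(T,E[i])=0$ for $i\neq0$. Thus $E\in\calH$.
\end{proof}

In particular, $\calD$ has a Serre functor $\Serre$. By Lemma~\ref{lem:Kunneth}(3), we have $\Serre E\simeq\cox E(-1)[2]$ for elementary $E$. Consequently, each of the functors $(1)$, $[1]$, and $\Serre$ permutes the isomorphism classes of elementary objects, and
\begin{equation}\label{eq:shifts}
\ell(E(1))=\ell(E)+2h,\qquad
\ell(E[1])=\ell(E)+hn,\qquad
\ell(\Serre E)=\ell(E)+hn+\kappa.
\end{equation}

\subsection{Truncation by levels}

\begin{defn}
For $r\in\Z$, define full subcategories of $\calD$ by
\begin{align*}
\calD_{\leq r}&:=\{X\mid\calD(E,X)=0\text{ for all elementary $E$ with }\ell(E)>r\},\\
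\calD_{\geq r}&:=\{X\mid\calD(X,Y)=0\text{ for all }Y\in\calD_{\leq r-1}\}.
\end{align*}
Put $\calD_{[a,b]}:=\calD_{\geq a}\cap\calD_{\leq b}$. An object is \textit{pure} if it lies in $\calD_{[r,r]}$ for some $r$.
\end{defn}

These subcategories are closed under extensions and direct summands. By \eqref{eq:shifts}, the functors $(1)$, $[1]$, and $\Serre$ raise their indices by $2h$, $hn$, and $hn+\kappa$, respectively. Elementary objects are pure by Lemma~\ref{lem:Kunneth}(2).

\begin{eg}
Let $Q=(1\to2)$ and $\hgt P_2=0$. On a graded pair $X=(A\subset B)$, the functors $\ev_U$ for $U$ of height $0$, $1$, and $2$ take the values $B$, $A$, and $(B/A)[-1]$. Hence $X\in\calD_{\leq r}$ if and only if the non-free indecomposable summands $J$ of $A$, $B$, and $B/A$ satisfy $3\hgt J\leq r-n$, $3\hgt J\leq r$, and $3\hgt J\leq r+n$, respectively. The condition on $B/A$ is the one supplied by reflection.
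\end{eg}

\begin{prop}\label{prop:truncation}
Every object of $\calD$ lies in some $\calD_{[a,b]}$. For $a\leq b$ and $X\in\calD_{[a,b]}$, there exists a distinguished triangle
\[
X'\to X\to X''\to X'[1]
\]
with $X'\in\calD_{[a+1,b]}$ and $X''\in\calD_{[a,a]}$.
\end{prop}

\begin{proof}
Fix $r\in\Z$ and choose $q$ such that $r\leq h(q+n)<r+h$. Take $T$ and $\calH$ as in Lemma~\ref{lem:tilting}, and let $H^i$ denote cohomology with values in $\calH$. Let $E\in\calH$ be elementary and satisfy \eqref{eq:spread}. Then
\[
\ell(E[i])\geq hq+hn\geq r\quad(i\geq1),\qquad
\ell(E[i])\leq hq+hn-h-n<r\quad(i\leq-1).
\]
Let $\mathcal{F}\subset\calH$ consist of the objects receiving no non-zero morphism from such an $E$ with $\ell(E)\geq r$. Since the summands of $T$ are among the objects $E$, we obtain
\[
\calD_{\leq r-1}=\{X\mid H^iX=0\text{ for }i<0,\ H^0X\in\mathcal{F}\}.
\]
The class $\mathcal{F}$ is closed under subobjects and extensions, and all objects of $\calH$ have finite length. Hence $\mathcal{F}$ is the torsion-free class of a torsion pair $(\mathcal{T},\mathcal{F})$. Tilting at a torsion pair yields a t-structure \cite[Proposition~I.2.1]{HRS}. This means that
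\[
\calD_{\geq r}=\{X\mid H^iX=0\text{ for }i>0,\ H^0X\in\mathcal{T}\}
\]
and that every $X$ fits into a distinguished triangle $X'\to X\to X''\to X'[1]$ with $X'\in\calD_{\geq r}$ and $X''\in\calD_{\leq r-1}$.

These descriptions show that $X[i]\in\calD_{\geq r}$ and $X[-i]\in\calD_{\leq r-1}$ for large $i$, which proves the first assertion. For the second, take $r=a+1$. Then $X''$ is an extension of $X'[1]$ by $X$, so it lies in $\calD_{\geq a}$. Likewise, $X'$ is an extension of $X$ by $X''[-1]$, so it lies in $\calD_{\leq b}$.
\end{proof}

\begin{cor}\label{cor:vanishing}
Let $X\in\calD_{\leq a}$ and $Y\in\calD_{\geq b}$. Then $\calD(X,Y(j)[i])=0$ whenever
\[
b+2hj+(i-1)hn>a+\kappa.
\]
\end{cor}

\begin{proof}
The dual of this space is $\calD(Y(j)[i],\Serre X)$. Here $Y(j)[i]\in\calD_{\geq b+2hj+ihn}$ and $\Serre X\in\calD_{\leq a+hn+\kappa}$.
\end{proof}

\section{Filtered representations}\label{sec:filtered}

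In this section, we relate representations over $\Lambda$ to graded representations. We still assume no inequality between $h$ and $n$.

\subsection{Lifts and their resolutions}

\begin{defn}\label{def:lift}
A \textit{filtration} of a representation $M$ over $\Lambda$ is a descending chain of subrepresentations $(F^iM)_{i\in\Z}$ such that $\pi F^iM\subset F^{i+1}M$ for all $i$, $F^iM=M$ for $i\ll0$, and $F^iM=0$ for $i\gg0$. Then
\[
\gr M:=\bigoplus_iF^iM/F^{i+1}M
\]
is a graded representation, on which $z$ is induced by $\pi$. A \textit{lift} of a graded representation $X$ is a filtered representation $M$ with an identification $\gr M=X$.
\end{defn}

A lift of a monic representation is monic. We define $M(j)$ by $F^i(M(j)):=F^{i+j}M$. Let $F^j\Hom(M,N)$ consist of the homomorphisms that map $F^iM$ into $F^{i+j}N$ for all $i$. This is a finite filtration of $\Hom(M,N)$, and we call the elements of $F^0\Hom(M,N)$ \textit{filtered}. Passing to graded pieces gives an injective \textit{symbol map}
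\begin{equation}\label{eq:symbol}
F^j\Hom(M,N)/F^{j+1}\Hom(M,N)\to\Hom(\gr M,\gr N)_j.
\end{equation}
We say that the morphisms in its image \textit{lift}. Since filtrations are finite, a complex of filtered maps that is exact after applying $\gr$ is exact on each $F^i$. In particular, a filtered map whose symbol is invertible is a filtered isomorphism.

A \textit{filtered projective} is a finite direct sum of representations $I_v(\Lambda)$ with shifts of their $\pi$-adic filtrations. Every graded projective has such a lift. If $M$ is a filtered projective, then \eqref{eq:symbol} is bijective, and filtered maps from $M$ factor through any filtered map that is surjective on each $F^i$. Both statements follow from $\Hom(I_v(\Lambda),N)=N_v$.

A \textit{filtered resolution over $X$} is a complex $P=(\dots\to P_1\to P_0)$ of filtered projectives and filtered maps such that $\gr P$ is a projective resolution of $X$.

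\begin{lem}\label{lem:resolution}
If $P$ is a filtered resolution over $X$, then $H_0(P)$ with the quotient filtration is a lift of $X$. Every lift arises in this way. Every filtered map between two such lifts is induced by a filtered chain map.
\end{lem}

\begin{proof}
Suppose that $x\in F^{i'}P_1$ and $dx\in F^iP_0$ with $i'<i$. The symbol of $x$ is a cycle in $\gr P$, and hence a boundary. Subtracting a boundary, we can move $x$ into $F^{i'+1}P_1$ without changing $dx$. Thus $dP_1\cap F^iP_0=dF^iP_1$, which gives $\gr H_0(P)=X$.

Conversely, let $M$ be a lift of $X$. Lift a surjection from a graded projective onto $X$ to a filtered map $P_0\to M$. This map is surjective on each $F^i$, so its kernel, with the induced filtration, is a lift of the kernel of $\gr P_0\to X$. Iterating gives $P$. The last assertion follows from the usual comparison argument, because the augmented resolutions are exact on each $F^i$.
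\end{proof}

From now on, each lift is equipped with a chosen filtered resolution.

\subsection{The first obstruction}

Let $M$ and $N$ be lifts of $X$ and $Y$, with filtered resolutions $(P,d)$ and $(P',d')$. Put
\[
C^i_j:=\prod_mF^j\Hom(P_m,P'_{m-i}),\qquad
\partial\varphi:=d'\varphi-(-1)^i\varphi d\quad(\varphi\in C^i_j).
\]
The complex $C_j/C_{j+1}$ is the complex of maps of degree $j$ from $\gr P$ to $\gr P'$. Its $i$-th cohomology is $\Ext^i(X,Y)_j$. A series $\sum_{j\geq0}\varphi_j$ with $\varphi_j\in C^i_j$ is a finite sum in each component, and hence is well defined.

\begin{defn}
Let
\[
o_{M,N}\colon\Hom(X,Y)_0\to\Ext^1(X,Y)_1
\]
be the connecting homomorphism of $0\to C_1/C_2\to C_0/C_2\to C_0/C_1\to0$. Explicitly, $o_{M,N}(f)$ is the class of $\partial\varphi$, where the symbol of $\varphi\in C^0_0$ is a chain map over $f$. We omit the subscripts when the lifts are clear.
\end{defn}

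\begin{lem}\label{lem:obstruction}
\leavevmode
\begin{enumerate}
\item For composable morphisms $f$ and $g$ between graded representations with chosen lifts, we have $o(gf)=o(g)f+g\,o(f)$.
\item If $\Ext^1(X,Y)_j=0$ for $j\geq2$, then $f\colon X\to Y$ lifts to a filtered map $M\to N$ if and only if $o_{M,N}(f)=0$.
\item If $X$ is monic and $f\colon X\to Y$ factors through a graded projective, then $f$ lifts and $o_{M,N}(f)=0$.
\item If $\Ext^2(X,X)_j=0$ for $j\geq1$, then $X$ has a lift. In this case, for every lift $M$ of $X$ and every $\xi\in\Ext^1(X,X)_1$, there exists a lift $M'$ of $X$ with $o_{M,M'}(1_X)=\xi$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) This is the identity $\partial(\psi\varphi)=(\partial\psi)\varphi+\psi(\partial\varphi)$.

(2) If $f$ lifts, then we can take $\varphi$ to be a chain map by Lemma~\ref{lem:resolution}, so $o(f)=0$. This direction needs no hypothesis. Conversely, suppose that $o(f)=0$. If $\partial\varphi\in C^1_j$ with $j\geq1$, then its class in $\Ext^1(X,Y)_j$ vanishes. Changing $\varphi$ by an element of $C^0_j$, we obtain $\partial\varphi\in C^1_{j+1}$. The sum of all these corrections turns $\varphi$ into a filtered chain map, which induces a lift of $f$.

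(3) Let $f$ factor through $\gr P''$, where $P''$ is a filtered projective. The groups $\Ext^1(X,\gr P'')_j$ vanish by Lemma~\ref{lem:monic}(2), and so do the groups $\Ext^1(\gr P'',Y)_j$. By (2), both factors lift. Hence $f$ lifts and $o(f)=0$.

(4) Lift the terms of a graded projective resolution of $X$ to filtered projectives $P_m$, and lift its differential $\bar d$ to a filtered map $d$. Define $C^i_j$ as above with $P'=P$. Then $d^2\in C^2_1$. Suppose that $d^2\in C^2_j$ with $j\geq1$. Since $d^2$ commutes with $d$, its symbol is a $2$-cocycle. By assumption, this symbol equals $\bar d\bar\chi+\bar\chi\bar d$, where $\bar\chi$ is the symbol of some $\chi\in C^1_j$. Then $(d-\chi)^2\in C^2_{j+1}$. Summing these corrections gives a filtered resolution over $X$, and hence a lift.

For the second assertion, let $(P,d)$ be the filtered resolution of $M$. Choose $\chi\in C^1_1$ whose symbol is a cocycle representing $\xi$. Then $(d+\chi)^2\in C^2_2$. The same procedure gives a differential $d'\in d+\chi+C^1_2$. Let $M'$ be the lift defined by $(P,d')$. Taking $\varphi=1$, we see that $o_{M,M'}(1_X)$ is the class of $d'-d$, which is $\xi$.
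\end{proof}

\subsection{Reflection of a filtration}

The following operation exchanges a subobject and a quotient of $\gr M$, while leaving the underlying representation $M$ unchanged.

\begin{lem}\label{lem:modification}
Let $M$ be filtered, and let $0\to Y\to\gr M\to Z\to0$ be an exact sequence of graded representations. Then $M$ has another filtration, whose associated graded representation $\gr'M$ fits into an exact sequence
\[
0\to Z(1)\to\gr'M\to Y\to0.
\]
\end{lem}

\begin{proof}
Let $G^i\subset F^iM$ be the preimage of $Y_i$. Then $G^{i+1}\subset F^{i+1}M\subset G^i$. Since $zY_i\subset Y_{i+1}$, we have $\pi G^i\subset G^{i+1}$, so $(G^i)$ is a filtration. The representation $G^i/G^{i+1}$ contains $F^{i+1}M/G^{i+1}=Z_{i+1}$ with quotient $G^i/F^{i+1}M=Y_i$. These identifications are compatible with multiplication by $\pi$.
\end{proof}

\begin{defn}
Let $\calW$ be the class of graded monic representations that lie in $\calD_{[0,2h-1]}$.
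\end{defn}

Note that $\calW$ contains all graded projectives.

\begin{prop}\label{prop:window}
For every $M\in\Mon(Q,\Lambda)$, there exist a projective $P$ and a filtration of $M\oplus P$ such that $\gr(M\oplus P)\in\calW$.
\end{prop}

\begin{proof}
Embed $M$ into a projective representation by Lemma~\ref{lem:monic}(3), and restrict the $\pi$-adic filtration to $M$. Then $\gr M$ embeds into a graded projective, so it is monic. By Proposition~\ref{prop:truncation}, after shifting the filtration we have $\gr M\in\calD_{[a,2h-1]}$ for some $a\leq0$. It suffices to show that, if $a<0$, we can replace $a$ by $a+1$ after adding a projective to $M$ and changing the filtration.

Take a triangle $X'\to\gr M\to Z\to X'[1]$ as in Proposition~\ref{prop:truncation}. By Fact~\ref{fact:Buchweitz}, we may assume that $Z$ is a graded monic representation and that $\gr M\to Z$ is a morphism of graded representations. After adding a filtered projective to $M$, we may also assume that this morphism is surjective. Its kernel $Y$ is monic and is isomorphic to $X'$ in $\calD$.

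Now apply Lemma~\ref{lem:modification}. We have $Y\in\calD_{[a+1,2h-1]}$ and $Z(1)\in\calD_{[a+2h,a+2h]}$, where $a+1\leq a+2h\leq2h-1$. Therefore the extension $\gr'M$ is monic and lies in $\calD_{[a+1,2h-1]}$.
\end{proof}

\section{Comparison of coefficient rings}\label{sec:comparison}

In this section, we prove Theorem~\ref{main:A}. We assume from now on that $\kappa<2h$.

\subsection{A coherent choice of lifts}

\begin{lem}\label{lem:window}
Let $X,Y\in\calW$.
\begin{enumerate}
\item $\calD(X,Y(j))=0$ for $j\leq-1$.
\item $\Ext^1(X,Y)_j=0$ for $j\geq2$. If $\kappa\leq0$, this also holds for $j=1$.
\item $\Ext^2(X,Y)_j=0$ for $j\geq1$.
\end{enumerate}
Moreover, for every $r\in\Z$, $Z\in\calD_{\leq r}$, and $Z'\in\calD_{\geq r}$, we have
\begin{equation}\label{eq:upwards}
\calD(Z,Z'(1)[i])=0\qquad(i\geq1).
\end{equation}
\end{lem}

\begin{proof}
For (1), note that $X\in\calD_{\geq0}$ and $Y(j)\in\calD_{\leq-1}$. Assertions (2) and (3) follow from Corollary~\ref{cor:vanishing} with $a=2h-1$ and $b=0$, using $\kappa<2h$ and $\kappa<hn$. The last assertion is the case $a=b=r$ and $j=1$.
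\end{proof}

Thus all parts of Lemma~\ref{lem:obstruction} apply to objects of $\calW$, and two lifts of $X\in\calW$ differ by a class in $\Ext^1(X,X)_1$. Over $\Lb$, the representation $X$ itself is a preferred lift, and all morphisms lift to these preferred lifts. The next proposition provides a replacement over $\Lambda$.

\begin{prop}\label{prop:coherent}
One can choose a lift $L(X)$ of each $X\in\calW$ such that
\[
o_{L(X),L(Y)}(f)=0
\]
for all $X,Y\in\calW$ and all morphisms $f\colon X\to Y$.
\end{prop}

\begin{proof}
Put $\calW_r:=\calW\cap\calD_{\geq r}$. By descending induction on $r=2h,\dots,0$, we choose lifts $L_r(X)$ of all $X\in\calW_r$ for which the obstructions of all morphisms in $\calW_r$ vanish. The objects of $\calW_{2h}$ are zero in $\calD$, so any lifts will do for $r=2h$. Suppose that $L_{r+1}$ has been chosen.

Let $X\in\calW_r$. By Proposition~\ref{prop:truncation} and Fact~\ref{fact:Buchweitz}, there is a morphism of graded representations $\iota_X\colon X'\to X$ with $X'\in\calW_{r+1}$ whose cone $X''$ lies in $\calD_{[r,r]}$. For every $Y\in\calW_r$, the spaces $\calD(X'',Y(1)[1])$ and $\calD(X'',Y(1)[2])$ vanish by \eqref{eq:upwards}. Hence
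\begin{equation}\label{eq:restriction}
\Ext^1(X,Y)_1\to\Ext^1(X',Y)_1,\qquad\xi\mapsto\xi\iota_X,
\end{equation}
is bijective.

Take any lift $M$ of $X$. By \eqref{eq:restriction} with $Y=X$, there exists $\xi\in\Ext^1(X,X)_1$ such that $\xi\iota_X=-o_{L_{r+1}(X'),M}(\iota_X)$. By Lemma~\ref{lem:obstruction}(4), we can choose $L_r(X)$ with $o_{M,L_r(X)}(1_X)=\xi$. Lemma~\ref{lem:obstruction}(1) then gives
\[
o_{L_{r+1}(X'),L_r(X)}(\iota_X)=0.
\]

Now let $f\colon X\to Y$ be a morphism in $\calW_r$. We use the lifts $L_r$ for $X$ and $Y$, and the lifts $L_{r+1}$ for $X'$ and $Y'$. Since $\calD(X',Y'')=0$, there exists $f'\colon X'\to Y'$ such that $f\iota_X-\iota_Yf'$ factors through a projective. By Lemma~\ref{lem:obstruction}(1) and (3) and the induction hypothesis,
\[
o(f)\iota_X=o(f\iota_X)=o(\iota_Yf')=\iota_Y\,o(f')=0.
\]
The injectivity of \eqref{eq:restriction} gives $o(f)=0$. This finishes the induction, and we put $L:=L_0$.
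\end{proof}

\subsection{Parameters independent of the ring}

Fix lifts $L(X)$ as in Proposition~\ref{prop:coherent}. For a lift $M$ of $X\in\calW$, put
\[
\xi(M):=o_{L(X),M}(1_X)\in\Ext^1(X,X)_1.
\]
Let $N$ be a lift of $Y\in\calW$, and let $f\colon X\to Y$. We compute $o_{L(X),N}(f)$ by Lemma~\ref{lem:obstruction}(1) in two ways, first through $M$ and then through $L(Y)$. The results are $o_{M,N}(f)+f\,\xi(M)$ and $\xi(N)f$. Hence
\begin{equation}\label{eq:inner}
o_{M,N}(f)=\xi(N)f-f\,\xi(M).
\end{equation}

\begin{defn}
A \textit{parameter} is a pair $\delta=(X,\xi)$ with $X\in\calW$ and $\xi\in\Ext^1(X,X)_1$. We denote by $M_R(\delta)$ a lift of $X$ with $\xi(M_R(\delta))=\xi$.
\end{defn}

Such a lift exists by Lemma~\ref{lem:obstruction}(4). It is unique up to filtered isomorphism, because $1_X$ lifts to a map between any two choices by \eqref{eq:inner} and Lemma~\ref{lem:obstruction}(2). Note that the parameters depend on $R$ only through $k$.

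\begin{prop}\label{prop:hom}
For parameters $\delta=(X,\xi)$ and $\delta'=(Y,\eta)$, we have
\[
\langle M_R(\delta),M_R(\delta')\rangle
=\sum_{j\neq0}\dim\Hom(X,Y)_j+\dim\{f\in\Hom(X,Y)_0\mid\eta f=f\xi\}.
\]
\end{prop}

\begin{proof}
Put $M:=M_R(\delta)$ and $N:=M_R(\delta')$. The left-hand side is the sum over $j$ of the dimensions of the images of the symbol maps \eqref{eq:symbol}. We apply Lemma~\ref{lem:obstruction} to $M$ and $N(j)$.
\begin{description}[font=\normalfont\scshape]
\item[Case 1] $j\leq-1$. By Lemma~\ref{lem:window}(1), every morphism $X\to Y(j)$ factors through a projective, so it lifts.
\item[Case 2] $j\geq1$. By Lemma~\ref{lem:window}(2), we have $\Ext^1(X,Y(j))_i=0$ for all $i\geq1$, so every morphism $X\to Y(j)$ lifts.
\item[Case 3] $j=0$. By \eqref{eq:inner}, a morphism $f$ lifts if and only if $\eta f=f\xi$.
\end{description}
Adding the three contributions proves the formula.
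\end{proof}

\subsection{The bijection}

\begin{thm}\label{thm:comparison}
Suppose that $\kappa<2h$. Then there exists a bijection $\Phi$ from the isomorphism classes in $\Mon(Q,\Lambda)$ to those in $\Mon(Q,\Lb)$ with the properties \textup{(1)--(4)} of Theorem~\textup{\ref{main:A}} and the following further property:
\begin{enumerate}[start=5]
\item if $M$ is a lift of a pure graded monic representation $X$, then $\Phi M$ is $X$ with its grading forgotten.
\end{enumerate}
\end{thm}

\begin{proof}
We apply the preceding constructions both to $R$ and to $R_0:=k[[z]]$. Let $G_R$ be the split Grothendieck group of $\Mon(Q,\Lambda)$. By the Krull--Schmidt theorem, it is free on the indecomposables. The form $\langle-,-\rangle$ extends bilinearly to $G_R$, and its left radical is zero by Lemma~\ref{lem:lengths}(1).

Let $G$ be the free abelian group on the parameters $(X,\xi)$, with $X$ running through representatives of the isomorphism classes in $\calW$. Equip $G$ with the bilinear form given by the right-hand side in Proposition~\ref{prop:hom}. The homomorphism
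\[
\rho_R\colon G\to G_R,\qquad\delta\mapsto[M_R(\delta)],
\]
preserves the forms. Its image contains the projectives, so it is surjective by Proposition~\ref{prop:window}. Its kernel is therefore the left radical of $G$. The same holds for $\rho_{R_0}$. We thus obtain an isometric isomorphism $\Phi\colon G_R\to G_{R_0}$ with $\Phi[M_R(\delta)]=[M_{R_0}(\delta)]$.

We first check (5) in these groups. Let $X$ be pure and monic. After a shift, we may assume that $X\in\calW$. By \eqref{eq:upwards}, we have $\Ext^1(X,X)_1=0$, so every lift $M$ of $X$ is isomorphic to $M_R(X,0)$. Over $R_0$, one lift is $X$ itself, filtered by $F^iX=\bigoplus_{j\geq i}X_j$. Hence $\Phi[M]=[X]$.

This applies to $I_v(R/\pi^i)$ with its $\pi$-adic filtration. Indeed, the associated graded representation is $P_v\otimes J_{0,i}$ for $1\leq i<n$ and is projective for $i=n$. It also applies to $\rad I_v(\Lambda)$ with the filtration induced from $I_v(\Lambda)$. The associated graded representation is then $\rad I_v(\Lb)$, which is isomorphic in $\calD$ to the elementary object $(S_v\otimes J_{0,1})[-1]$, where $S_v$ is the simple $kQ$-module at $v$. Consequently,
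\begin{equation}\label{eq:tests}
\Phi[I_v(R/\pi^i)]=[I_v(k[z]/(z^i))],\qquad
\Phi[\rad I_v(\Lambda)]=[\rad I_v(\Lb)].
\end{equation}

We next show that $\Phi$ takes classes of representations to classes of representations. Let $M\in\Mon(Q,\Lambda)$. By Proposition~\ref{prop:window}, we have
\[
M\oplus\bigoplus_vI_v(\Lambda)^{m_v}\simeq M_R(\delta)
\]
for some parameter $\delta$ and integers $m_v\geq0$. By \eqref{eq:tests} and Lemma~\ref{lem:lengths}(2), the multiplicity of $I_v(\Lb)$ in $M_{R_0}(\delta)$ equals that of $I_v(\Lambda)$ in $M_R(\delta)$, which is at least $m_v$. Hence
\[
\Phi[M]=[M_{R_0}(\delta)]-\sum_vm_v[I_v(\Lb)]
\]
is the class of a direct summand of $M_{R_0}(\delta)$. The same argument applies to $\Phi^{-1}$. Thus $\Phi$ restricts to a bijection on isomorphism classes that satisfies (1), (2), and (5). Property (3) follows from \eqref{eq:tests}, since $\langle I_v(R/\pi^i),M\rangle$ is the length of $\Hom(R/\pi^i,M_v)$.

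Finally, let $k$ have $q$ elements. Write $M\simeq\bigoplus_sN_s^{m_s}$ with pairwise non-isomorphic indecomposables $N_s$. The finite division ring $\End N_s/\rad\End N_s$ is a field with $q^{d_s}$ elements, where $d_s$ is its length. Therefore
\[
|\Aut M|=q^{\langle M,M\rangle}\prod_sq^{-d_sm_s^2}\,|\mathrm{GL}_{m_s}(\F_{q^{d_s}})|.
\]
By (2) and Lemma~\ref{lem:lengths}(3), the numbers $d_s$ are preserved by $\Phi$. This proves (4).
\end{proof}

\section{Application to subgroups of abelian groups}\label{sec:application}

In this section, we deduce the remaining results of the introduction.

\subsection{Types of subquotients and orbits of subgroups}

\begin{prop}\label{prop:subquotients}
Let $Q=(1\to\dots\to m)$, and suppose that $\kappa<2h$. For every chain $0=M_0\subset M_1\subset\dots\subset M_m$ of $\Lambda$-modules and all $0\leq u<v\leq m$, the modules $M_v/M_u$ and $(\Phi M)_v/(\Phi M)_u$ have the same type.
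\end{prop}

\begin{proof}
Fix $1\leq i\leq n$. Define a chain $N$ of ideals of $\Lambda$ by
\[
N_w:=\begin{cases}
0&\text{if }w\leq u,\\
\pi^{n-i}\Lambda&\text{if }u<w\leq v,\\
\Lambda&\text{if }w>v.
\end{cases}
\]
Let $P\subset N$ be the projective subrepresentation with $P_w=\Lambda$ for $w>v$ and $P_w=0$ otherwise. We have $\Hom(M,N/P)\simeq\Hom(M_v/M_u,R/\pi^i)$. By Lemma~\ref{lem:monic}(2), this module has length $\langle M,N\rangle-\langle M,P\rangle$.

Filter $N$ by restricting the $\pi$-adic filtration of $\Lambda$. If $i=n$, then $\gr N$ is projective. Otherwise, $\gr N$ is isomorphic in $\calD$ to $\gr N/\gr P=U\otimes J_{n-i,n}$, where $U$ is the indecomposable $kQ$-module supported on $\{u+1,\dots,v\}$. In both cases, $\gr N$ is pure. By Theorem~\ref{thm:comparison}(5), the chains $\Phi N$ and $\Phi P$ are given by the same formulas over $\Lb$. Hence the above length is preserved by $\Phi$ for every $i$.
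\end{proof}

\begin{cor}\label{cor:orbits}
Let $B$ be a finite abelian group with $p^{11}B=0$, and let $V$ be the nilpotent $\F_p[z]$-module of the same type. Then $\Phi$ induces a bijection from the $\Aut(B)$-orbits of subgroups of $B$ to the $\Aut(V)$-orbits of submodules of $V$ that preserves type, cotype, and the size of the orbit.
\end{cor}

\begin{proof}
Take $R=\Z_{(p)}$, $Q=A_2$, and $n=11$. Then $h=3$ and $\kappa=5<2h$. The orbits of subgroups of $B$ are the isomorphism classes of pairs whose ambient group has the type of $B$, and similarly for $V$. Theorem~\ref{thm:comparison} and Proposition~\ref{prop:subquotients} give a bijection preserving type and cotype. The orbit of $A$ has $|\Aut(0\subset B)|/|\Aut(A\subset B)|$ elements, and $\Phi$ preserves the orders of both groups.
\end{proof}

\subsection{Classification in exponent \texorpdfstring{$p^6$}{p6}}

\begin{thm}\label{thm:tame}
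Suppose that $\kappa\leq0$. Then every indecomposable graded monic representation $X$ has a lift $M_X$, unique up to filtered isomorphism, and $\Phi M_X$ is $X$ with its grading forgotten. The $M_X$ are precisely the indecomposables of $\Mon(Q,\Lambda)$, and $M_X\simeq M_Y$ in $\Mon(Q,\Lambda)$ if and only if $X\simeq Y(j)$ for some $j\in\Z$.
\end{thm}

\begin{proof}
By Corollary~\ref{cor:vanishing}, we have $\calD(X'',X'[1])=0$ for $X''\in\calD_{\leq a}$ and $X'\in\calD_{\geq a+1}$. Thus the triangles of Proposition~\ref{prop:truncation} split, and every object of $\calD$ is a finite direct sum of pure objects. An indecomposable graded monic representation $X$ is zero or indecomposable in $\calD$, so it is pure. Hence a shift of $X$ lies in $\calW$.

By Lemma~\ref{lem:window}(2), all parameters have $\xi=0$. Every object of $\calW$ therefore has a unique lift up to filtered isomorphism. This gives $M_X$, and Theorem~\ref{thm:comparison}(5) identifies $\Phi M_X$.

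An indecomposable graded module over a finite-dimensional graded algebra remains indecomposable when the grading is forgotten. Two such modules become isomorphic if and only if they differ by a shift; see \cite{GG}. It follows from Theorem~\ref{thm:comparison} that $M_X$ is indecomposable and that the isomorphism criterion holds.

Let $M\in\Mon(Q,\Lambda)$ be indecomposable. By Proposition~\ref{prop:window}, it is a direct summand of a lift of some $X\in\calW$. Write $X=\bigoplus_sX_s$ with each $X_s$ indecomposable. By uniqueness, this lift is isomorphic to $\bigoplus_sM_{X_s}$. The Krull--Schmidt theorem gives $M\simeq M_{X_s}$ for some $s$.
\end{proof}

For an arbitrary field $k$, Ringel and Schmidmeier \cite{RS08} list all indecomposable pairs $U\subset V$ of $k[z]/(z^6)$-modules, and they show that each of them admits a grading. The latter fact is also the case $R=k[[z]]$ of Theorem~\ref{thm:tame}.

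\begin{cor}\label{cor:Birkhoff}
Let $p$ be a prime, and choose a grading on each pair $U\subset V$ in the list of Ringel and Schmidmeier over $\F_p$. For each of these graded pairs, there is, up to isomorphism, exactly one pair $A\subset B$ of finite abelian groups with $p^6B=0$ that has a filtration with associated graded pair $U\subset V$. The pairs obtained in this way are indecomposable and pairwise non-isomorphic, and every indecomposable pair with $p^6B=0$ occurs. The groups $A$, $B$, and $B/A$ have the same types as $U$, $V$, and $V/U$, respectively.
\end{cor}

\begin{proof}
For $Q=A_2$ and $n=6$, we have $\kappa=0$. Apply Theorem~\ref{thm:tame} and Proposition~\ref{prop:subquotients} to $R=\Z_{(p)}$ and $\pi=p$.
\end{proof}

The proof of Lemma~\ref{lem:obstruction}(4) produces these pairs: one replaces $z$ by $p$ in a graded projective resolution and then adds correction terms of higher filtration degree.

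\appendix

\section{Proofs of Lemmas~\texorpdfstring{\ref{lem:monic} and~\ref{lem:lengths}}{2.1 and 2.2}}\label{app:proofs}

\begin{proof}[Proof of Lemma~\ref{lem:monic}]
Since $Q$ is a tree, each $I_v(C)$ is monic. The rest of (1) follows from the definition and the snake lemma.

We claim that every monic $M$ is an iterated extension of representations $I_v(C)$. For a vertex $w$, let $C_w(M)$ be the cokernel of $\bigoplus_{u\to w}M_u\to M_w$. If $M\neq0$, choose $v$ such that $M_v\neq0$ and $M_u=0$ for all arrows $u\to v$. The counit $\varepsilon\colon I_v(M_v)\to M$ induces an isomorphism on $C_v$, and $C_w(I_v(M_v))=0$ for $w\neq v$. Thus every $C_w(\varepsilon)$ is injective. By the snake lemma and induction along the arrows, $\varepsilon$ is injective and its cokernel is monic. The claim follows by induction on the length of $M$.

If $P$ is projective, then its value at $v$ is a free $\Lambda$-module, which is injective. By adjunction, $\Ext^i(I_v(C),P)=0$ for $i\geq1$. Together with the claim, this proves (2).

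Each $I_v(C)$ has projective dimension at most $1$ over the path algebra $RQ$, and hence so does $M$. Choose a projective resolution $0\to P'\to P\to M\to0$ over $RQ$. The snake lemma for multiplication by $\pi^n$ embeds $M$ into the projective $\Lambda Q$-module $P'/\pi^nP'$. This proves (3).
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:lengths}]
(1) We follow \cite{Bon}. If $M'=0$, then $\langle M,M\rangle=0$ and $M=0$. Otherwise, choose generators $f_1,\dots,f_r$ of the $R$-module $\Hom(M,M')$, and let $K$ be the kernel of the resulting map $M^r\to M'$. Then $K$ is monic, and
\[
0\to\Hom(N,K)\to\Hom(N,M^r)\to\Hom(N,M')\to0
\]
is exact for $N=M$. For $N=M'$, this sequence is left exact and its terms have the same lengths, so it is exact as well. Hence $M'$ is a direct summand of $M^r$. Therefore $M$ and $M'$ have a common indecomposable summand. We cancel it and use induction on the length of $M'$.

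(2) We may assume that $M$ is indecomposable. A homomorphism $M\to I_v(\Lambda)$ whose image is not contained in the radical is surjective, and hence is an isomorphism. So the difference is $0$ unless $M\simeq I_v(\Lambda)$. In that case it is the length of $\Lambda/\pi\Lambda$, which is $1$.

(3) Let $d$ be the length of $\End M/\rad\End M$. Each $\Hom(M,N)$ is a module over the local ring $\End M$, so $d$ divides $\langle M,N\rangle$. Choose generators $f_1,\dots,f_r$ of the $R$-module $\rad\End M$, and let $K$ be the kernel of the resulting map $M^r\to M$. The image of $\Hom(M,M^r)\to\End M$ is $\rad\End M$. Hence $d=(1-r)\langle M,M\rangle+\langle M,K\rangle$, which proves the assertion.
\end{proof}

\end{document}
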